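# EM learns every univariate Gaussian location mixture: global convergence and rates for over-specified EM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the standard EM algorithm, which updates both weights and means, for fitting $k$ unit-covariance Gaussians to a mixture of $m\le k$ of them. On the line, population EM converges to the true mixture if and only if its initial means take at least $m$ distinct values. No separation, over-parameterization or randomization is needed. With probability tending to one, sample EM succeeds from all these initializations simultaneously.

In every dimension and for every true mixture, sample EM started near the truth reaches Wasserstein error $O((d\log n/n)^{1/4})$ in $O(\sqrt{n/d})$ steps. For Gaussian data this holds from every initialization. The first result is special to the line: we construct a planar mixture whose likelihood has a bad, attracting local maximum for every $k\ge m$.

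## 1. Introduction

Let $\phi_\theta$ be the density of $N(\theta,I_d)$, and put $\phi=\phi_0$. The true mixing measure is $G^*=\sum_{i=1}^m\pi_i\delta_{a_i}$, with distinct $a_i$ and positive $\pi_i$. The data law $P^*$ has density $p=\sum_i\pi_i\phi_{a_i}$. We fit $G=\sum_{j=1}^kw_j\delta_{\theta_j}$, with density $f=\sum_jw_j\phi_{\theta_j}$. Throughout, $k\ge m$ and the initial weights are positive.

Write $Pg=\int g\,dP$. One EM step for a data law $P$ is

$$
\psi_j=\frac{w_j\phi_{\theta_j}}{f},\qquad w_j'=P\psi_j,\qquad \theta_j'=\frac{P[\psi_j\,x]}{P\psi_j}.
$$

*Population EM* uses $P=P^*$. *Sample EM* uses the empirical law $P_n$ of $n\ge2$ independent observations, with the same sample at every step. The iterates are denoted $G_t$.

We measure error by the Wasserstein distance $W_2(G)=W_2(G,G^*)$, the Hellinger distance $H(G)=\|\sqrt f-\sqrt p\|_2$, and $K(G)=\mathrm{KL}(p\|f)$.

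### Previous results

Dwivedi, Ho, Khamaru, Wainwright, Jordan and Yu [1] took $m=1$ and $k=2$, with fixed weights and means constrained to be $\pm\theta$. For equal weights they proved error $(d/n)^{1/4-\alpha}$, for any small $\alpha>0$, after about $\sqrt{n/d}$ steps. Their simulations suggested the exponent $1/4$ for general over-specified mixtures with unknown weights and means. They left the analysis of that case open.

Global convergence of standard EM is known for two components with equal weights or symmetric means [2–6]. For symmetric means, Xu, Hsu and Maleki [4] showed that estimating the weight removes a spurious optimum.

For three components, Jin et al. [7] answered a question of Srebro by exhibiting bad local maxima, already on the line. Their fitted weights are held equal. Their theorem is commonly taken to rule out global convergence when $k=m\ge3$ (see [9, 10]).

For $m=1$ and any $k$, Xu, Fazel and Du [8] proved $K=O(t^{-1/2})$ for population gradient EM. The strongest result for general $m$ is due to Zhou, Xu, Fazel and Du [9]. It assumes separation at least of order $\sqrt{dk}$ and $k\gtrsim m\log m$. Their algorithm takes small gradient steps in the means and nearly optimizes the weights at each step. From a random start it achieves $K=O(t^{-2})$, and $K\le\epsilon$ with $\tilde O(\epsilon^{-2})$ samples. Zhang et al. [10] show that gradient EM can need exponential time in high dimension at smaller separation.

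### New results

**Theorem 1 (global convergence).** Let $G^*$ be arbitrary. In (a) and (b), let $d=1$.

**(a)** Population EM converges to $G^*$ if and only if the initial means take at least $m$ distinct values. In that case $K(G_t)=O(t^{-2})$ and $W_2(G_t)=O(t^{-1/2})$.

**(b)** There is $C=C(G^*,k)$ such that the following holds with probability tending to one as $n\to\infty$. For every initialization with at least $m$ distinct means, there is a finite $t_0$ such that sample EM satisfies

$$
H(G_t)+W_2(G_t)^2\le C\Big(\frac1{t-t_0}+\sqrt{\frac{\log n}{n}}\Big)\qquad\text{for all }t>t_0.
$$

For a fixed initialization, $t_0$ can be taken independent of $n$ and of the sample.

**(c)** In any dimension, if the true means are collinear, every local maximum of the population likelihood over weights and means is global.

Thus, on the line, the traps of [7] disappear once the weights are updated, even when $k=m$.

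**Theorem 2 (rates in every dimension).** There are $h_0,c,C>0$, depending on $k$, the $\pi_i$ and the distances $|a_i-a_l|$, but not on $d$, with the following properties.

**(a)** If $H(G_0)\le h_0$, population EM satisfies $K(G_t)\le Ct^{-2}$ and $W_2(G_t)^2\le C/t$ for $t\ge1$. Here the constants may instead be chosen to depend only on $G^*$ and $d$, and not on $k$.

**(b)** Let $\varepsilon=\sqrt{d\log n/n}\le c$. With probability at least $1-C/n$, for every $G_0$ with $H(G_0)\le h_0$ and with means within distance $n$ of $a_1$, sample EM satisfies

$$
H(G_t)+W_2(G_t)^2\le C\,(1/t+\varepsilon)\qquad\text{for all }t\ge1.
$$

**(c)** If $m=1$, part (b) holds with no condition on $G_0$.

Up to the logarithm, this proves the upper bound suggested by the simulations of [1], for all $m$, $k$ and $d$. It also shows that EM estimates the density at a nearly parametric rate.

The exponent of $t$ is optimal. For $m=1$, $k=2$ and a symmetric start, population EM is the iteration of [1], and Theorem 2 there gives $W_2(G_t)\gtrsim t^{-1/2}$.

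**Corollary 3.** Fix any $G^*$ in any dimension. Draw the initial means independently from a fixed law of full support, and take equal weights. Update only the weights for the first $\lceil C\log k\rceil$ steps, then run population EM. With probability at least $1-me^{-ck}$, the iterates converge to $G^*$ at the rates of Theorem 2(a). The constants do not depend on $k$.

**Theorem 4 (failure in the plane).** There is a mixture of $m=11$ Gaussians in $\mathbb R^2$ such that, for every $k\ge11$, the population likelihood over weights and means has a non-global local maximum. Population EM converges to the corresponding mixture from a nonempty open set of initializations.

Our constants are not explicit, and we give no polynomial bound on $t_0$. In contrast, the bounds of [9] are polynomial under their separation assumption. We do not settle whether the initial phase in Corollary 3 can be omitted when $d\ge2$.

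### Ideas and credit

On the line, every wrong fixed point of EM has fewer than $m$ distinct means, and it is unstable in two ways. Components away from its atoms gain weight, and components sharing an atom are pushed apart. By the pigeonhole principle, one of these must happen.

We obtain this structure by counting zeros. That method, and oscillation properties of under-fitted mixtures, go back to Lindsay and to Lindsay and Roeder [11, 12]. The new step is to use it to control every EM trajectory.

For Theorem 2 we construct a direction of ascent and bound its empirical fluctuations. Test functions and ascent directions are used in related ways in [9, 13], and Lemma 4.1 is an identifiability bound of the kind introduced by Chen [14].

## 2. Basic facts

For a data law $P$ and a fit $G$, put

$$
L(G)=P\log f,\qquad D(\theta)=P[\phi_\theta/f],\qquad T(\theta)=\theta+\nabla\log D(\theta).
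$$

Then $\int D\,dG=1$, and the EM step is

$$
w_j'=w_jD(\theta_j),\qquad \theta_j'=T(\theta_j).
$$

When $d=1$, $T'(\theta)$ is the variance of the law proportional to $(\phi_\theta/f)\,dP$. So $T$ is strictly increasing unless $P$ is a point mass, and EM then preserves the number of distinct means.

Jensen's inequality gives $\log(f'/f)\ge\sum_j\psi_j\log\frac{w_j'\phi_{\theta'_j}}{w_j\phi_{\theta_j}}$, where $f'$ is the updated density. Integrating,

$$
L(G')-L(G)\ \ge\ \Delta:=\sum_jw_j'\log\frac{w_j'}{w_j}+\frac12\sum_jw_j'|\theta_j'-\theta_j|^2. \tag{1}
$$

We will use

$$
\Delta=\int\Big(D\log D-D+1+\tfrac12D|\nabla\log D|^2\Big)dG\ \ge\ \sum_j\Big(\sqrt{w_j'}-\sqrt{w_j}\Big)^2+\frac12\sum_jw_j'|\theta_j'-\theta_j|^2. \tag{2}
$$

In particular, by Cauchy–Schwarz,

$$
\sum_j\big(|w_j'-w_j|+w_j'|\theta_j'-\theta_j|\big)\le4\sqrt\Delta. \tag{3}
$$

Write $D_G,T_G$ for the population versions of $D,T$. Call $G$ *stationary* if $D_G=1$ and $\nabla D_G=0$ on its support.

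**Lemma 2.1.** Suppose that $Q_n\to P^*$ and $G_n\to G$ weakly, and that $\sup_nQ_ne^{\lambda|x|}<\infty$ for every $\lambda$. Then the functions $D$ for $(Q_n,G_n)$ converge to $D_G$ locally uniformly, with all derivatives. If also $\Delta\to0$, then $G$ is stationary.

*Proof.* The fitted densities $f_n$ converge locally uniformly to $f$. Tightness gives $f_n\ge c\phi e^{-C|x|}$. Hence, for bounded $\theta$, each $\theta$-derivative of $\phi_\theta/f_n$ is at most $Ce^{C|x|}$ in absolute value. Uniform integrability gives the first claim.

The integrand in (2) is nonnegative. Multiply it by a compactly supported cutoff and pass to the limit to get the second claim. ∎

The next lemma is a known application of Stein's identity; compare [8, 15].

**Lemma 2.2.** A stationary $G$ is supported on the affine hull of the $a_i$.

*Proof.* Assume $a_1=0$, and let $v$ be orthogonal to all the $a_i$. Put $\bar\theta(x)=\sum_j\psi_j(x)\theta_j$. Stationarity and Gaussian integration by parts give

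$$
w_j\,v\cdot\theta_j=P^*[\psi_j\,v\cdot x]=P^*[\partial_v\psi_j]=w_j\,v\cdot\theta_j-P^*[\psi_j\,v\cdot\bar\theta].
$$

So $P^*[\psi_j\,v\cdot\bar\theta]=0$. Multiplying by $v\cdot\theta_j$ and summing gives $P^*(v\cdot\bar\theta)^2=0$. Gaussians with distinct means are linearly independent, so every $v\cdot\theta_j$ vanishes. ∎

## 3. Global convergence on the line

In this section $d=1$ and $a_1<\dots<a_m$.

### 3.1 The wrong fixed points

**Lemma 3.1.** Let $G\ne G^*$ be stationary, with $\ell$ distinct atoms. Then $\ell\le m-1$ and $\operatorname{supp}G\subset(a_1,a_m)$. Moreover,

$$
D_G>1\ \text{ off }\operatorname{supp}G,\qquad T_G'=1+D_G''>1\ \text{ on }\operatorname{supp}G.
$$

*Proof.* We use Descartes' rule of signs: if a nonzero signed measure $\nu$ with all exponential moments has at most $N$ sign changes, then $\int e^{\theta x}d\nu(x)$ has at most $N$ real zeros, counted with multiplicity. Indeed, applying $\frac d{d\theta}-z$, where $z$ is a point of sign change, removes that sign change from $\nu$. By Rolle's theorem it removes at most one zero, so the rule follows by induction.

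Let $N$ be the number of sign changes of $G^*-G$. Apply the rule successively to

$$
p(x)-f(x)=\phi(x)\int e^{x\theta}e^{-\theta^2/2}\,d(G^*-G)(\theta)
$$

and

$$
D_G(\theta)-1=e^{-\theta^2/2}\int e^{\theta x}\,\phi(x)\frac{p(x)-f(x)}{f(x)}\,dx .
$$

It shows that $D_G-1$ has at most $N$ zeros. Stationarity supplies $\ell$ double zeros, so $N\ge2\ell$.

Every negative atom of $G^*-G$ is an atom of $G$, and it accounts for at most two sign changes. Hence $N=2\ell$, and every atom of $G$ is a negative atom with a positive neighbour on each side. So each of the $\ell+1$ intervals of $\mathbb R\setminus\operatorname{supp}G$ contains a true mean. This proves the first two assertions.

It also follows that the zeros of $D_G-1$ are exactly the atoms of $G$, each of multiplicity exactly two. So $D_G-1$ does not change sign. Its sign is positive because

$$
\int(D_G-1)\,dG^*=\int\frac{(p-f)^2}f>0 .\qquad∎
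$$

Let $\mathcal B$ be the set of stationary $G\neq G^*$ with at most $k$ atoms. Its members have at most $m-1$ atoms, all in $[a_1,a_m]$. By Lemma 2.1, $\mathcal B$ is weakly compact.

The support is continuous on $\mathcal B$ in the Hausdorff metric. To see this, let $G_n\to G$ in $\mathcal B$. Each atom of $G$ is a limit of atoms of $G_n$. Conversely, any limit of atoms of $G_n$ solves $D_G=1$, so it is an atom of $G$ by Lemma 3.1.

Compactness now gives $\delta,\kappa>0$ such that, for every $G\in\mathcal B$,

$$
\operatorname{dist}(\theta,\operatorname{supp}G)\le2\delta\quad\Longrightarrow\quad\theta\in[a_1,a_m]\ \text{ and }\ T_G'(\theta)\ge1+3\kappa. \tag{4}
$$

### 3.2 Components in the tails

We must handle components with tiny weights and very large means. Put $q(x)=P^*[x,\infty)$. Standard Gaussian tail estimates give, as $x\to\infty$,

$$
q(x+1)=o(q(x)),\qquad\int_x^\infty q=o(q(x)),\qquad\phi(x-M)=o(q(x))\quad\text{for }M<a_m. \tag{5}
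$$

Call a law $P$ *regular* if, for some $s\in(-\infty,\infty]$,

$$
P(s+1,\infty)=0,\qquad\tfrac12q(x)\le P[x,\infty)\le2q(x)\quad\text{for all real }x\le s,
$$

and the mirror-image condition holds for the left tail. A regular law satisfies $P[x,\infty)\le2q(x-1)$ for all $x$. Hence regular laws have uniformly bounded exponential moments.

The law $P^*$ is regular, with $s=\infty$. The empirical law $P_n$ is regular with probability tending to one. For this take $s=a_m+\sqrt{2\log n}-\frac12$, so that $nq(s+1)\to0$ and $nq(s)\to\infty$. The first limit gives the support condition.

For the two-sided bound, consider the points where $q=(5/6)^i$, up to the first one beyond $s$. By Chebyshev's inequality, the ratio $P_n[x,\infty)/q(x)$ lies in $[4/5,6/5]$ at all these points, except with probability $O(1/(nq(s)))$. Monotonicity handles the points in between.

**Lemma 3.2.** Fix $M<a_m$. Let $(w,\theta)$ be a component produced by an EM step for a regular law $P$, and put $I=[\theta-3,\theta-2)$. As $\theta\to\infty$, uniformly over such laws and components,

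$$
w+\phi(\theta-3-M)=o(P(I)).
$$

*Proof.* The mean $\theta$ is a weighted average of the data, so $\theta\le s+1$. Thus, for large $\theta$,

$$
P(I)\ge\tfrac12q(\theta-3)-2q(\theta-2)\ge\tfrac14q(\theta-3).
$$

If $\psi$ is the responsibility that produced the component, then

$$
w=P[\psi\cdot(x-\theta+1)]\le P(x-\theta+1)_+\le2\int_{\theta-2}^\infty q .
$$

Now apply (5). ∎

### 3.3 Every trajectory approaches the truth

**Proposition 3.3.** For every $h>0$ there is a weak neighbourhood of $P^*$ with the following property. For each regular $P$ in it, every EM trajectory with at least $m$ distinct initial means satisfies $H(G_t)\le h$ for some $t\ge1$.

*Proof.* Suppose not. Then there are regular laws $Q_n\to P^*$ and, for each $n$, a trajectory with at least $m$ distinct means and with $H(G_t)>h$ for all $t\ge1$. We suppress its dependence on $n$, and write $D_t,T_t$ for its update functions.

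**Step 1: the trajectory stays near $\mathcal B$.** Since $L\le0$, (1) gives $\sum_t\Delta_t<\infty$. After deleting an initial segment, we may assume that every $G_t$ is the output of an EM step and that $\Delta_t\le1/n$ for all $t$.

The iterates form a tight family, because $\int\theta^2dG_t\le Q_nx^2$. By Lemma 2.1, every weak limit as $n\to\infty$, along any choice of times, lies in $\mathcal B$. In particular, $\mathcal B$ is nonempty.

Let $\bar G_t$ be a point of $\mathcal B$ nearest to $G_t$ in the bounded-Lipschitz metric, and put $S_t=\operatorname{supp}\bar G_t$. As $n\to\infty$, the following quantities tend to zero uniformly in $t$:

- the distance between $G_t$ and $\bar G_t$;
- the $C^1[a_1,a_m]$ norm of $T_t-T_{\bar G_t}$, by Lemma 2.1 and compactness of $\mathcal B$;
- the Hausdorff distance between $S_t$ and $S_{t+1}$, by (3) and uniform continuity of the support on $\mathcal B$.

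Using (4), for large $n$ and all $t$ we therefore have

$$
\begin{gathered}
T_t'\ge1+2\kappa\ \text{ within distance }2\delta\text{ of }S_t,\\
|T_t(b)-b|\le\kappa\delta\ \text{ for }b\in S_t,\qquad d_{\rm Haus}(S_t,S_{t+1})\le\kappa\delta .
\end{gathered}\tag{6}
$$

**Step 2: outside components stay outside.** Define

$$
O_t=\{j:\operatorname{dist}(\theta_j,S_t)\ge\delta\},\qquad u_t=\sum_{j\in O_t}w_j,
$$

where the weights and means are those of $G_t$.

Let $j\in O_t$ and $b\in S_t$. Monotonicity of $T_t$ and (6) give $|T_t(\theta_j)-T_t(b)|\ge(1+2\kappa)\delta$. The other two bounds in (6) then give $\operatorname{dist}(T_t(\theta_j),S_{t+1})\ge\delta$. Hence $O_t\subset O_{t+1}$.

**Step 3: there are no outside components.** We claim that, for large $n$ and all $t$ with $O_t\neq\emptyset$,

$$
\sum_{j\in O_t}\frac{w_j}{u_t}D_t(\theta_j)\ge1+\frac1n. \tag{7}
$$

Suppose (7) fails at a time $t_n$ for infinitely many $n$. Pass to a subsequence along which $O_{t_n}$ is constant and both $G_{t_n}$ and $\bar G_{t_n}$ tend to some $G\in\mathcal B$. We may also assume that, for $j\in O_{t_n}$,

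$$
w_j/u_{t_n}\to v_j,\qquad\theta_j\to z_j\in[-\infty,\infty].
$$

Then $\sum_jv_j=1$.

First suppose that $z_j$ is finite whenever $v_j>0$. These $z_j$ lie off $\operatorname{supp}G$. By Lemmas 2.1 and 3.1, the left side of (7) has lower limit at least $\sum_{v_j>0}v_jD_G(z_j)>1$. This is a contradiction.

Otherwise, by symmetry, we may assume that some $j$ has $v_j>0$ and $z_j=+\infty$. By (4), all means not indexed by $O_{t_n}$ are at most $M=a_m-\delta$. So on $I=[\theta_j-3,\theta_j-2)$ we have $f\le u_{t_n}+\phi(\theta_j-3-M)$. Since $u_{t_n}=O(w_j)$, Lemma 3.2 gives

$$
D_{t_n}(\theta_j)\ge\frac{\phi(3)\,Q_n(I)}{u_{t_n}+\phi(\theta_j-3-M)}\longrightarrow\infty .
$$

This is again a contradiction, and (7) follows.

Fix a large $n$. If some $O_t$ were nonempty, Step 2 and (7) would make $u_t$ grow geometrically forever. Since $u_t\le1$, every $O_t$ is empty.

**Step 4: the means repel each other.** Let $\gamma_t>0$ be the smallest gap between distinct means of $G_t$. There are at least $m$ distinct means. Each is within $\delta$ of $S_t$, and $|S_t|\le m-1$. Hence $\gamma_t<2\delta$ for all $t$.

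For any two means $\theta<\tilde\theta$, the intervals $[\theta,\theta+\gamma_t/2]$ and $[\tilde\theta-\gamma_t/2,\tilde\theta]$ have disjoint interiors and lie within $2\delta$ of $S_t$. Monotonicity and (6) give

$$
T_t(\tilde\theta)-T_t(\theta)\ge(1+2\kappa)\gamma_t .
$$

Thus $\gamma_{t+1}\ge(1+2\kappa)\gamma_t$ for all $t$, which contradicts $\gamma_t<2\delta$. ∎

### 3.4 Proof of Theorem 1

We use Theorem 2, whose proof does not rely on this section.

**(a)** Apply Proposition 3.3 with $P=P^*$ and $h=h_0$, and then Theorem 2(a). Conversely, equal means stay equal. A start with fewer than $m$ distinct means therefore has only limits with fewer than $m$ atoms.

**(b)** With probability tending to one, $P_n$ is regular, it lies in the neighbourhood of Proposition 3.3, and all observations are within distance $n$ of $a_1$. After one step the means lie in the convex hull of the data. So Theorem 2(b) applies from the time supplied by the proposition.

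For a fixed initialization, choose $t_0\ge1$ at which the population iterate has $H<h_0$. By Lemma 2.1 and induction, the sample iterate at time $t_0$ converges to it almost surely. This $t_0$ therefore works with probability tending to one.

**(c)** At a local maximum, the first-order conditions and $\int D_G\,dG=1$ show that $G$ is stationary. By Lemma 2.2 it lies on the true line. Hence $D_G(\theta)$ is the univariate function evaluated at the projection of $\theta$ on that line. Suppose $G\ne G^*$, so that Lemma 3.1 applies.

If some weight is zero, move its mean slightly to a point where $D_G>1$, and then give it a small weight. This increases $L$.

If all weights are positive, two means coincide, say $\theta_1=\theta_2$. Move them along the line by $s/w_1$ and $-s/w_2$. The likelihood changes by

$$
\tfrac12s^2(w_1^{-1}+w_2^{-1})D_G''(\theta_1)+O(s^3),
$$

which is positive for small $s\neq0$. Both cases contradict local maximality. ∎

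## 4. The likelihood gain near the truth

Now $d$ is arbitrary. Translate so that $a_1=0$. Put $\tau=\|f-p\|_1$ and $\chi^2=\int(p-f)^2/f$. We use the standard inequalities

$$
H^2\le\tau\le2H,\qquad\tau\le\chi,\qquad H^2\le K\le\chi^2 .
$$

The proofs in this section give constants depending only on $G^*$ and $d$. They also give constants depending on $k$ instead of $d$. Indeed, all the population integrals involved reduce to the span of the $a_i$ and $\theta_j$, which has dimension at most $m+k$.

Let $0<\rho\le1$ be small enough that the balls $U_i=B(a_i,\rho)$ are disjoint. Call a mean *far* if it lies in none of them. Define

$$
M_i=G(U_i),\qquad b_i=\int_{U_i}(\theta-a_i)\,dG,\qquad V=\int\min\{1,\min_i|\theta-a_i|^2\}\,dG .
$$

Until $\rho$ is fixed, constants that depend on it are written $C_\rho$.

**Lemma 4.1.** For every $G$,

$$
V\le C\tau,\qquad|M_i-\pi_i|+|b_i|\le C_\rho\tau,\qquad W_2(G)^2\le CH(G)\Big(1+\int|\theta|^4dG\Big)^{1/2}.
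$$

*Proof.* If $F(\theta)=\int u\phi_\theta$ with $u$ bounded, then $|\int F\,d(G-G^*)|\le\|u\|_\infty\tau$. Constants have this form. So do the Gaussians $e^{-\lambda|\theta-z|^2}$ with $0<\lambda\le1/4$, and, by differentiation, their polynomial multiples.

First take

$$
F(\theta)=\prod_i\big(1-e^{-|\theta-a_i|^2/(4m)}\big).
$$

Expanding the product shows that it has the required form. It vanishes at the $a_i$ and dominates a positive multiple of the integrand of $V$. Hence $V\le C\tau$.

Next take $F=Q(\theta)e^{-|\theta|^2/4}$, where $Q$ is a polynomial. The far mass is at most $V/\rho^2$, so Taylor's theorem gives

$$
\int F\,d(G-G^*)=\sum_i\big[F(a_i)(M_i-\pi_i)+\nabla F(a_i)\cdot b_i\big]+O(V/\rho^2).
$$

By Hermite interpolation we may prescribe the values and gradients of $F$ at the $a_i$. This proves the second bound.

For the third, use any fixed admissible $\rho$. Move the mass in $U_i$ to $a_i$, and the far mass to $a_1=0$. The squared transport cost is

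$$
\int|\theta|^2d(G-G^*)-\sum_i\big[2a_i\cdot b_i+|a_i|^2(M_i-\pi_i)\big].
$$

Correcting the weights afterwards costs $O(\tau)$. Finally,

$$
\int|\theta|^2d(G-G^*)=\int|x|^2(f-p)\le H\Big(2\int|x|^4(f+p)\Big)^{1/2}.\qquad∎
$$

**Lemma 4.2 (ascent direction).** There is $h_1>0$ such that the following holds whenever $H(G)\le h_1$. First, $\chi^2\le C\sqrt\tau$. Second, there are $\alpha_j\in\mathbb R$ and $\beta_j\in\mathbb R^d$, all bounded by $C$, such that

$$
\sum_jw_j\alpha_j=0,\qquad\sum_jw_j(\alpha_j^2+|\beta_j|^2)\le C\tau, \tag{8}
$$

and the function $g(x)=\sum_j\psi_j(x)\big(\alpha_j+\beta_j\cdot(x-\theta_j)\big)$ satisfies

$$
P^*g\ge\tfrac12\chi^2,\qquad P^*[g^2e^{|g|}]\le C\chi^2. \tag{9}
$$

*Proof.* We choose $\rho$ first and then $h_1$. By Lemma 4.1 we may assume $M_i\ge\pi_i/2$.

Let $E$ denote a function $Ce^{C|x|}$, where $C$ may change from line to line but does not depend on $\rho$. The mass in $U_1$ gives $f\ge\phi/E$. For $\theta\in\bigcup_iU_i$, the function $\phi_\theta$ and its first three $\theta$-derivatives are bounded by $E\phi$. In particular $r=p/f\le E$, and

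$$
\chi^2=\int(p-f)r\le\int(p-f)_+r\le(\tau\,P^*r^2)^{1/2}\le C\sqrt\tau .
$$

For far means, set $\alpha_j=-1$ and $\beta_j=0$. For $\theta_j\in U_i$, set

$$
\alpha_j=\frac{\pi_i-M_i}{M_i},\qquad\beta_j=-\frac{\theta_j-a_i}2-\frac{b_i}{2M_i}.
$$

These are bounded, and (8) follows from Lemma 4.1 once $\rho$ is fixed.

The factor $1/2$ is chosen to cancel the second-order terms. With $y=\theta-a_i$ and gradients taken in $\theta$, the trapezoid rule gives, for $\theta\in U_i$,

$$
\phi_\theta-\tfrac12y\cdot\nabla\phi_\theta=\phi_{a_i}+\tfrac12y\cdot\nabla\phi_{a_i}+O(|y|^3E\phi).
$$

We have $\int_{U_i}|y|^3dG\le\rho V$ and $\int_{U_i}|y|\,dG\le\sqrt V$. Therefore

$$
\begin{aligned}
\int_{U_i}\big(\phi_\theta-\tfrac12y\cdot\nabla\phi_\theta\big)dG&=M_i\phi_{a_i}+\tfrac12b_i\cdot\nabla\phi_{a_i}+O(\rho VE\phi),\\
-\frac{b_i}{2M_i}\cdot\int_{U_i}\nabla\phi_\theta\,dG&=-\tfrac12b_i\cdot\nabla\phi_{a_i}+O(|b_i|\sqrt V\,E\phi),\\
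\frac{\pi_i-M_i}{M_i}\int_{U_i}\phi_\theta\,dG&=(\pi_i-M_i)\phi_{a_i}+O(|\pi_i-M_i|\sqrt V\,E\phi).
\end{aligned}
$$

The left sides, summed over all three lines and all $i$, equal $f+gf$, because the far components cancel. By Lemma 4.1,

$$
gf=p-f+R,\qquad|R|\le(\rho\tau+C_\rho\tau^{3/2})E\phi. \tag{10}
$$

Since $\int gf=\sum_jw_j\alpha_j=0$, Cauchy–Schwarz and $\tau\le\chi$ give

$$
P^*g=\int g(p-f)=\chi^2+\int\frac{R(p-f)}f\ge\chi^2\big(1-C\rho-C_\rho\sqrt\tau\big).
$$

Choose $\rho$, and then $h_1$, so that the last factor is at least $1/2$. From now on $\rho$ is fixed and absorbed into all constants.

It remains to prove the moment bound. Let $\psi_{\rm far}$ be the sum of the far responsibilities. Put $g_0=g+\psi_{\rm far}$ and $f_{\rm near}=(1-\psi_{\rm far})f$. Taylor's theorem and Lemma 4.1 give $|p-f_{\rm near}|\le\tau E\phi$.

By (10), $g_0f=p-f_{\rm near}+R$, so $|g_0|\le\tau E$. By its definition, also $|g_0|\le C(1+|x|)$. Moreover,

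$$
0\le\psi_{\rm far}=1-r+\frac{p-f_{\rm near}}f\le(1-r)_++\tau E,\qquad P^*(1-r)_+^2\le\chi^2 .
$$

Since $\psi_{\rm far}\le1$, we have $g^2e^{|g|}\le4g_0^2e^{2|g_0|}+4e^2\psi_{\rm far}^2$. Its expectation is at most $C(\tau^2+\chi^2)\le C\chi^2$. ∎

**Lemma 4.3.** Suppose $H(G)\le h_1$. For any data law $P$ with $Pg\ge\chi^2/8$, the EM step satisfies $\Delta\ge c\chi^3$.

*Proof.* By the EM equations and (8),

$$
Pg=\sum_j\alpha_j(w_j'-w_j)+\sum_jw_j'\,\beta_j\cdot(\theta_j'-\theta_j).
$$

Apply Cauchy–Schwarz, (2), and $w_j'\le2w_j+2(\sqrt{w_j'}-\sqrt{w_j})^2$. This gives

$$
(Pg)^2\le C\Delta\sum_j(w_j+w_j')(\alpha_j^2+|\beta_j|^2)\le C\Delta(\tau+\Delta).
$$

Thus $\chi^4\le C\Delta(\chi+\Delta)$. The claim follows because $\chi\le C$. ∎

**Proof of Theorem 2(a).** By Lemma 4.2, $K(G_0)\le C\sqrt{h_0}\le h_1^2$ for small $h_0$. Since $K$ is nonincreasing, $H(G_t)\le h_1$ for all $t$. By (1), (9) and Lemma 4.3,

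$$
K(G_{t+1})\le K(G_t)-cK(G_t)^{3/2}.
$$

While $K$ is positive, $K^{-1/2}$ therefore increases by at least $c/2$ per step. This gives $K(G_t)\le Ct^{-2}$.

For $t\ge1$, Jensen's inequality gives $\int|\theta|^4dG_t\le P^*|\Pi x|^4\le C$, where $\Pi$ projects onto the span of the means of $G_t$. Lemma 4.1 then gives $W_2(G_t)^2\le C/t$. ∎

**Proof of Corollary 3.** Use the constants that do not depend on $k$, and fix a small $\eta>0$. With probability at least $1-me^{-ck}$, each $a_i$ is within $\eta$ of some initial mean $\theta_{j(i)}$. Put $\tilde p=\sum_i\pi_i\phi_{\theta_{j(i)}}$. By convexity, $\mathrm{KL}(\tilde p\|p)\le\eta^2/2$.

While the means are frozen, Jensen's inequality gives

$$
\sum_i\pi_i\log\frac{w'_{j(i)}}{w_{j(i)}}=\sum_i\pi_i\log D_G(\theta_{j(i)})\ge\int\tilde p\log\frac pf\ge\mathrm{KL}(\tilde p\|f)-\frac{\eta^2}2 .
$$

The left side sums over time to at most $\log k$. So within $\lceil2\eta^{-2}\log k\rceil$ steps, some iterate has $\mathrm{KL}(\tilde p\|f)\le\eta^2$. That iterate has $H\le2\eta$, and hence $K\le C\sqrt\eta$ by Lemma 4.2.

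Weight updates do not increase $K$, by the proof of (1). For small $\eta$ the first phase thus ends with $H\le h_0$, and Theorem 2(a) applies. ∎

## 5. Sample EM

In this section constants may depend on $k$, but not on $d$. Put $K_n(G)=P_n\log(p/f)$. By (1), each sample EM step decreases $K_n$ by at least $\Delta$.

### 5.1 Uniform deviation bounds

Since $\varepsilon\le c$, all observations lie in the ball $B_n=\{|x|\le n\}$ with probability at least $1-1/n$. On this event, all means produced by EM lie in $B_n$ too.

We use the following union bound. Suppose every function $u$ in a family satisfies $P^*e^u\le1$. Suppose also that the family can be divided into $n^{Cd}$ classes, each of diameter at most $1/n$ in the supremum norm on $B_n$. Markov's inequality gives $\Pr(P_nu>s)\le e^{-ns}$. Applying it to one member of each class gives

$$
\sup_uP_nu\le C\varepsilon^2\qquad\text{with probability at least }1-2/n. \tag{11}
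$$

Let $G$ range over fits with means in $B_n$. We apply (11) to four families.

| Function $u$ | Range | Conclusion |
|---|---|---|
| $\frac12\log(f/p)+\frac12H^2$ | all $G$ | (A) $K_n\ge H^2-C\varepsilon^2$ |
| $\log(p/f)-\chi^2$ | $H\le h_1$ | (B) $K_n\le\chi^2+C\varepsilon^2$ |
| $\lambda(\chi^2/4-g)$ | $H\le h_1$ | (C) $P_ng\ge\chi^2/4-C\varepsilon^2$ |
| $\pm\varepsilon(Y-P^*Y)-C\varepsilon^2$ | $Y$ as below | (D) $\lvert P_nY-P^*Y\rvert\le C\varepsilon$ |

In the last row, $Y$ is of one of two types:

- $((v\cdot x)^2-\Lambda)_+$, with $|v|=1$ and $1\le\Lambda\le n$;
- $\psi_j(x)(\alpha+\beta\cdot(x-\theta_j))$, with $|\alpha|,|\beta|\le1$ and $|\theta_j|$ at most any prescribed constant.

*The exponential moments.* In the first two rows, $P^*e^u$ equals $(1-H^2/2)e^{H^2/2}$ and $(1+\chi^2)e^{-\chi^2}$ respectively. Both are at most one. In the third row, (9) gives

$$
P^*e^{-\lambda g}\le1-\lambda\chi^2/2+C\lambda^2\chi^2\le e^{-\lambda\chi^2/4}
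$$

for a small constant $\lambda$. In the fourth, the variables $Y$ are uniformly sub-exponential, so $P^*e^{\pm\varepsilon(Y-P^*Y)}\le e^{C\varepsilon^2}$.

*The covering condition.* On $B_n$, any two component densities have ratio at most $e^{2n^2}$. Some weight is at least $1/k$. Hence raising all log-weights below $-n^3$ to $-n^3$ changes $\log f$ and the $\psi_j$ by at most $e^{-n}$.

Now treat the means, log-weights, coefficients and additive constants as free parameters. There are $O(d)$ of them, each of size at most $n^C$. Each $u$ is $n^C$-Lipschitz in them, uniformly on $B_n$. A grid gives the required classes.

So (A)–(D) hold simultaneously with probability at least $1-C/n$. We work on this event.

### 5.2 Proof of Theorem 2(b)

By (B) and Lemma 4.2, $K_n(G_0)\le C\sqrt{h_0}+C\varepsilon^2$. Since $K_n$ is nonincreasing, (A) gives $H(G_t)\le h_1$ for all $t$, provided $h_0$ and $c$ are small.

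Let $A$ be a large constant, and suppose $K_n(G_t)\ge A\varepsilon^2$. Then (B) gives $\chi^2\ge K_n(G_t)/2$, and (C) gives $P_ng\ge\chi^2/8$. By Lemma 4.3,

$$
K_n(G_{t+1})\le K_n(G_t)-cK_n(G_t)^{3/2}.
$$

Once $K_n$ falls below $A\varepsilon^2$, it stays below. Hence $K_n(G_t)\le C(t^{-2}+\varepsilon^2)$, and (A) gives $H(G_t)\le C(1/t+\varepsilon)$.

To bound $W_2$, let $(w,\theta)$ be a component produced by a sample EM step from a responsibility $\psi$. Take a unit vector $v$ parallel to $\theta$, and put $\Lambda=\min(w^{-1/2},n)$. Jensen's inequality, (D) and $P^*(v\cdot x)^4\le C$ give

$$
w|\theta|^2\le P_n[\psi\,(v\cdot x)^2]\le w\Lambda+\frac C\Lambda+C\varepsilon\le C(\sqrt w+\varepsilon). \tag{12}
$$

Form $\tilde G$ from $G_t$ by moving every component of weight below $\varepsilon^2$ to the origin. By (12), $W_2(G_t,\tilde G)^2\le C\varepsilon$. The moved mass is at most $k\varepsilon^2$, so $H(\tilde G)\le H(G_t)+C\varepsilon$.

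Every other component has $w|\theta|^4\le C$, again by (12). Lemma 4.1 applied to $\tilde G$ now gives $W_2(G_t)^2\le C(H(G_t)+\varepsilon)$. ∎

### 5.3 Proof of Theorem 2(c)

Here $p=\phi$. Whatever the initialization, Jensen's inequality gives

$$
L(G_1)\ge P_n\sum_j\psi_j\log\frac{w_j'\phi_{\theta_j'}}{\psi_j}\ge-\log k+P_n\log\phi .
$$

The last step uses that $\theta_j'$ maximizes $P_n[\psi_j\log\phi_\theta]$. Thus $K_n(G_1)\le\log k$. By (12), all iterates with $t\ge1$ satisfy $\int|\theta|^2dG_t\le C$.

There is $c_1>0$ such that every fit with this moment bound and with $H\ge h_0$ has an index $j$ for which

$$
w_j\ge c_1,\qquad|P^*\psi_j-w_j|+|P^*[\psi_j\cdot(x-\theta_j)]|\ge c_1 .
$$

Otherwise, take a sequence of counterexamples with $c_1\to0$, rotate their means into $\mathbb R^k$, and pass to a weak limit. By Lemma 2.1 the limit is stationary, and it has $H\ge h_0$. This contradicts Lemma 2.2.

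For this index, $|\theta_j|^2\le C/c_1$. So (D) gives $|w_j'-w_j|+w_j'|\theta_j'-\theta_j|\ge c_1/2$, and (3) gives $\Delta\ge c_1^2/64$.

Since $K_n\ge-C\varepsilon^2$ by (A), the iterates reach $H\le h_0$ within a number of steps depending only on $k$. Apply part (b) from that time. The earlier iterates satisfy the claimed bound after enlarging $C$. ∎

## 6. Proof of Theorem 4

Identify $\mathbb R^2$ with $\mathbb C$, and let $\omega=e^{2\pi i/5}$. Define

$$
\mu_s=\frac16\Big(\delta_0+\sum_{l=0}^4\delta_{s\omega^l}\Big),\qquad\nu=\frac15\sum_{l=0}^4\delta_{-\omega^l},\qquad G^*=(1-\eta)\mu_s+\eta\nu .
$$

We take $s>0$ small, and then $\eta>0$ small. We will find a six-atom local maximum near $\mu_s$ whose central atom cannot profitably be split.

Let $f_s$ and $f_\nu$ be the mixture densities of $\mu_s$ and $\nu$. Use the inner product $\langle u,v\rangle=\int uv/f_s$. Let $\mathcal T$ be the span of the functions $\phi_\theta$ and their first $\theta$-derivatives, at the six atoms of $\mu_s$. Write $u^\perp$ for the component of $u$ orthogonal to $\mathcal T$.

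**Step 1: a sign computation.** The Hermite expansion gives

$$
A_s:=\frac15\sum_l\phi_{s\omega^l}=\phi\,\big(1+s^2u_2+s^4u_4+s^5u_5+O(s^6)\big).
$$

Here $u_N$ is the average of $\mathrm{He}_N(\omega^l\cdot x)/N!$ over $l$. In this step, remainders carry a factor $e^{C|x|}$. The polynomials $1,u_2,u_4,u_5$ are nonzero and orthogonal in $L^2(\phi)$. Direct averaging gives

$$
u_2\phi=\tfrac14\operatorname{tr}\nabla^2\phi,\qquad u_5(x)=\operatorname{Re}(x^5)/1920 .
$$

The part of $\mathcal T$ invariant under the symmetries of the pentagon is spanned by $\phi$, $A_s$ and $\partial_sA_s$. It has the basis

$$
\phi,\qquad\frac{A_s-\phi}{s^2},\qquad\frac{s\,\partial_sA_s-2(A_s-\phi)}{2s^4},
$$

which tends to $\phi,\ u_2\phi,\ u_4\phi$ as $s\to0$. It also contains

$$
4(A_s-\phi)-s\,\partial_sA_s=\phi\,\big(2s^2u_2-s^5u_5+O(s^6)\big).
$$

Therefore $2s^{-3}(u_2\phi)^\perp=\big((u_5+O(s))\phi\big)^\perp$.

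An invariant function projects onto the invariant part of $\mathcal T$, and $u_5\phi$ is orthogonal to the limiting basis. Dominated convergence and harmonicity of $u_5$ thus give

$$
2s^{-3}\langle(u_2\phi)^\perp,f_\nu\rangle\longrightarrow\int u_5f_\nu=\int u_5\,d\nu=-\frac1{1920}.
$$

Fix $s$ so small that $\langle(u_2\phi)^\perp,f_\nu\rangle<0$.

**Step 2: the six-component fit.** At a stationary point, consider a linear variation of the weights and means, with mean velocities $v_j$. If $\dot f$ is the first variation of the density, differentiating twice gives

$$
\ddot L=-P^*(\dot f/f)^2+\sum_jw_j\,v_j^\top\nabla^2D_G(\theta_j)\,v_j. \tag{13}
$$

At $\eta=0$ and $G=\mu_s$ we have $D_G\equiv1$. Gaussians at distinct points and their first derivatives are linearly independent. So the six-component Hessian is negative definite there.

For small $\eta$, the implicit function theorem gives a smooth family of stationary six-atom fits $G^\eta$ with negative definite Hessian. By local uniqueness, $G^\eta$ has the symmetries of the pentagon. In particular, its central atom stays at $0$.

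The density of $G^\eta$ is $f_s+\eta\dot f+O(\eta^2)$, with $\dot f\in\mathcal T$. Hence, locally in $C^2$,

$$
D_{G^\eta}(\theta)-1=\eta\,\langle\phi_\theta,\ f_\nu-f_s-\dot f\rangle+O(\eta^2).
$$

Stationarity forces $f_\nu-f_s-\dot f$ to be orthogonal to $\mathcal T$. Since $f_s+\dot f\in\mathcal T$, this function equals $f_\nu^\perp$. By Step 1,

$$
\operatorname{tr}\nabla^2D_{G^\eta}(0)=4\eta\,\langle(u_2\phi)^\perp,f_\nu\rangle+O(\eta^2)<0
$$

for small $\eta>0$. Fivefold symmetry makes this Hessian a multiple of the identity, so it is negative definite. Fix such an $\eta$.

**Step 3: any number of components.** Represent $G^\eta$ with $k$ components by splitting the central weight into $k-5$ positive parts. Let $\xi$ record the proportions of this split. Let $\zeta$ record the deviations of all remaining parameters, including each central mean.

Every point $(\xi,0)$ is stationary, with the same likelihood $L_0$. By (13), the Hessian in $\zeta$ equals the six-component Hessian, evaluated at the weighted average central velocity $\bar v$, plus

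$$
\sum_{j\ \rm central}w_j\,(v_j-\bar v)^\top\nabla^2D_{G^\eta}(0)\,(v_j-\bar v).
$$

So it is negative definite. Near any such point, $L_0-L\asymp|\zeta|^2$, and the point is a local maximum. It is not global when $k\ge11$, because $G^\eta$ has six atoms and $G^*$ has eleven.

**Step 4: attraction.** In a small neighbourhood of such a point, the weights are bounded below and $L_0-L\le C|\nabla L|^2$. The gradient along the simplex is determined by the quantities $(w_j'-w_j)/w_j$ and $w_j'(\theta_j'-\theta_j)$.

Let $\sigma$ be the length of the EM step in parameter space. As long as an iterate and its successor lie in the neighbourhood, (1) and (2) give

$$
L_0-L\ \lesssim\ |\nabla L|^2\ \lesssim\ \sigma^2\ \lesssim\ \Delta\ \le\ L_0-L .
$$

Thus $L_0-L$ decreases geometrically, and the total path length is $O\big(\sqrt{L_0-L(G_0)}\big)$. The EM map is continuous and fixes the chosen point. Every sufficiently close start therefore remains in the neighbourhood and converges to a representation of $G^\eta$. ∎
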